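\documentclass[12pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\ball}{\mathbb B}
\newcommand{\sphere}{\mathbb S^{n-1}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Su}{S_u^\lambda}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\dint}{\,\mathrm d}
\DeclarePairedDelimiter\scpr{\langle}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
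\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Exponential loss of memory for random $\lambda$-Steiner processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Steiner symmetrization and Blaschke's shaking are the two ends of a family of operations, the $\lambda$-Steiner symmetrizations. Kipp and Sagmeister proved that, in the plane, random iteration converges only at the two ends. We show that a convergence theorem nevertheless holds for every $\lambda$ and in every dimension: two sets of equal volume and finite first moment that are symmetrized in the same random directions approach each other exponentially fast. No convexity is needed. Consequently, all sets of a given volume are attracted to one random convex body, whose law is the unique stationary distribution of the process. The ball and the triangle are special instances of this body. We obtain exponential convergence of planar random shaking processes and of random Steiner processes, as well as the conjectured compact recurrence in all dimensions.
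\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $n\ge2$. We write $\cM$ for the space of Borel subsets of $\R^n$ of volume one, modulo null sets. It is complete and separable for the metric $\vol(A\sd A')$. A \emph{convex body} is a compact convex set with non-empty interior, and $\cK\subset\cM$ denotes the set of convex bodies of volume one. Since our operations commute with dilations, fixing the volume costs nothing. Besides the Hausdorff distance $d_{\mathrm H}$ and the Banach--Mazur distance $d_{\mathrm{BM}}$, we use
\[
\delta(K,L)\coloneqq\inf\{\log(st)\mid s,t\ge1,\ \exists y,z\in\R^n\colon t^{-1}(K-y)\subset L-z\subset s(K-y)\}.
\]

The following operations were introduced, for convex bodies, by Kipp and Sagmeister \cite{KS}.

\begin{definition}
Let $\lambda\in[0,\frac12]$, $u\in\sphere$, and let $A$ be a Borel set of finite volume. For $y\in u^\perp$, let $w_{A,u}(y)$ be the length of $A\cap(y+\R u)$. The \emph{$\lambda$-Steiner symmetral} of $A$ is, up to a null set,
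\[
\Su A\coloneqq\{y+zu\mid y\in u^\perp,\ -\lambda w_{A,u}(y)\le z\le(1-\lambda)w_{A,u}(y)\}.
\]
Let $u_1,u_2,\dots$ be independent and distributed according to the uniform probability measure $\sigma$ on $\sphere$. The \emph{random $\lambda$-Steiner process starting at $A$} is
\[
A_t\coloneqq S^\lambda_{u_t}\cdots S^\lambda_{u_1}A,\qquad t\in\N_0.
\]
Processes with different initial sets are always driven by the same directions.
\end{definition}

For $\lambda=\frac12$, this is Steiner symmetrization. By a theorem of Mani-Levitska \cite{ML}, the random process starting at a convex body converges to a ball almost surely; see \cite{VS,Vol,BF} for more general sets. For $\lambda=0$, it is the \emph{shaking} with which Blaschke solved Sylvester's four-point problem \cite{Bla}; see also \cite{CCG}. Kipp and Sagmeister asked whether convergence is generic or exceptional in this family, and they settled the planar case \cite[Thm.~1.8]{KS}. Random shaking converges to a triangle modulo $\SL(2,\R)$, whereas for $0<\lambda<\frac12$ the process diverges almost surely, even modulo affine maps. They conjecture that for $n\ge3$ it diverges whenever $\lambda<\frac12$. This leaves the behavior of almost the whole family undescribed.

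\begin{question}\label{q:main}
Is there a limit theorem for random $\lambda$-Steiner processes that holds for all $n$ and $\lambda$ and contains the convergence to balls and to triangles? If so, how fast is the convergence?
\end{question}

Our answer is that the process always forgets its initial set. Let $B\in\cK$ be the centered ball of volume one, and let $m(A)\coloneqq\int_A|x|\dint x$.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there are constants $c,C>0$ such that
\[
\E\vol(A_t\sd B_t)\le C\,e^{-ct}\sqrt{m(A)}
\]
for all $\lambda\in[0,\frac12]$, all $A\in\cM$ and all $t\in\N$.
\end{theorem}

The exponential order is optimal for every $n$ and $\lambda$ (Remark~\ref{rem:sharp}). For convex bodies, the conclusion holds in the stronger metrics as well.

\begin{corollary}\label{cor:convex}
There is $c=c(n)>0$ such that, for all $\lambda\in[0,\frac12]$ and $K,L\in\cK$, almost surely
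\[
\delta(K_t,L_t)\le e^{-ct}\quad\text{and}\quad d_{\mathrm H}(K_t,L_t)\le e^{-ct}\qquad\text{for all large }t.
\]
In particular, the following hold almost surely for all large $t$.
\begin{enumerate}[label=(\roman*)]
\item If $\lambda=\frac12$, then $d_{\mathrm H}(K_t,B)\le e^{-ct}$.
\item If $\lambda=0$, $n=2$ and $T$ is a triangle, then $\log d_{\mathrm{BM}}(K_t,T)\le e^{-ct}$.
\end{enumerate}
\end{corollary}

Part (ii) answers the question on the speed of random shaking in \cite[Rem.~4.7]{KS}. We know of no earlier rate for any $\lambda<\frac12$. For $\lambda=\frac12$ and convex bodies, Klartag \cite{Kla} obtained the order $e^{-c\sqrt t}$ for well-chosen directions, and Coupier--Davydov \cite{CD} obtained it for random directions. Without convexity, Burchard--Fortier \cite{BF} proved a bound of order $1/t$.

Since $B_t$ is convex and depends only on the directions, Theorem~\ref{thm:main} says that every set follows one moving convex body. If the operations are composed in the opposite order, this body comes to rest.

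\begin{theorem}\label{thm:limit}
For every $\lambda\in[0,\frac12]$ there is a random convex body $Z^\lambda=Z^\lambda(u_1,u_2,\dots)\in\cK$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, $S^\lambda_{u_1}\cdots S^\lambda_{u_t}A\to Z^\lambda$ simultaneously for all $A\in\cM$. Moreover,
\[
\E\vol\big((S^\lambda_{u_1}\cdots S^\lambda_{u_t}A)\sd Z^\lambda\big)\le Ce^{-ct}\sqrt{m(A)}.
\]
\item The law $\mu_\lambda$ of $Z^\lambda$ is the only stationary distribution of the process on $\cM$, and $A_t$ converges to it in distribution for every $A\in\cM$.
\item We have $Z^{1/2}=B$, and $Z^0$ is a triangle if $n=2$. If $\varepsilon=|\lambda-\lambda'|>0$, then $\E\vol(Z^\lambda\sd Z^{\lambda'})\le C\varepsilon\log(1/\varepsilon)$.
\end{enumerate}
Here $c,C>0$ depend only on $n$.
\end{theorem}

Thus Mani-Levitska's theorem extends to the whole family. What is special about Steiner symmetrization is that its limit is not random.

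We call the support $\cA_\lambda\subset\cK$ of $\mu_\lambda$ the \emph{attractor}. To describe its role, we recall two notions from \cite{KS}. For a closed subgroup $G\le\GL(n,\R)$, two bodies are \emph{$G$-equivalent} if one is a translate of an image of the other under $G$. Convergence \emph{modulo $G$} refers to the metric that $\delta$ induces on the equivalence classes. The operation $S^\lambda$ is \emph{compactly recurrent} if the process starting at any convex body almost surely returns infinitely often to some deterministic $\delta$-compact set.

\begin{theorem}\label{thm:attractor}
Let $n\ge2$ and $\lambda\in[0,\frac12]$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, for every $A\in\cM$, the empirical distributions of $A_1,\dots,A_t$ converge weakly to $\mu_\lambda$, and the set of accumulation points of $(A_t)$ is $\cA_\lambda$.
\item A set $L\in\cM$ belongs to $\cA_\lambda$ if and only if every $A\in\cM$ can be brought arbitrarily close to $L$ by finitely many $\lambda$-Steiner symmetrizations.
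\item The operation $S^\lambda$ is compactly recurrent.
\item Let $G\le\GL(n,\R)$ be closed and $K\in\cK$. If all members of $\cA_\lambda$ are $G$-equivalent, then $(K_t)$ almost surely converges modulo $G$, at an exponential rate. Otherwise, it almost surely diverges modulo $G$.
\end{enumerate}
\end{theorem}

Part (iii) is \cite[Conj.~7.1]{KS}. Part (iv) shows that the probability asked for in \cite[Question~1.3]{KS} is always $0$ or $1$ and does not depend on $K$.

Let us outline the proof of Theorem~\ref{thm:main}. Many convergence proofs for Steiner symmetrization use a decreasing functional such as $\int_A|x|^2\dint x$, which is tied to the invariant ball. For general $\lambda$, no invariant body is available, so we integrate the gauge function of the moving body $B_t$ over $A_t$. This \emph{energy} never increases (Section~\ref{sec:basic}), and $B_t$ often has a non-degenerate shape (Section~\ref{sec:bounded}). At such times, a fixed fraction of the energy is lost on average (Section~\ref{sec:loss}). The main difficulty is visible for $\lambda=0$. There the origin lies on a flat side of $B_t$, and chords that end on this side need not lose any energy. We therefore prove an isoperimetric inequality for the chords that stay in a half-space (Section~\ref{sec:chords}). Sections~\ref{sec:proof} and~\ref{sec:limit} contain the proofs of the theorems, and Section~\ref{sec:remarks} lists what they leave undecided.

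\section{Basic properties of \texorpdfstring{$\lambda$}{lambda}-Steiner symmetrization}\label{sec:basic}

We write $\ball$ for the Euclidean unit ball, $\kappa_n$ for its volume, $P_u$ for the orthogonal projection onto $u^\perp$, and $\cH$ for the $(n-1)$-dimensional Hausdorff measure. On the space of lines we use the measure $\Lambda$ given by
\[
\int F\dint\Lambda=\int_{\sphere}\int_{u^\perp}F(y+\R u)\dint y\dint\sigma(u).
\]
By Fubini's theorem, every Borel function $h\ge0$ satisfies
\begin{equation}\label{eq:fubini}
\int\!\!\int_\ell h(x,\ell)\dint x\dint\Lambda(\ell)=\int_{\R^n}\int_{\sphere}h(x,x+\R u)\dint\sigma(u)\dint x .
\end{equation}
Since projections do not increase $\cH$, the lines that meet a Borel set $E$ have measure at most $\cH(E)$.

The map $\Su$ preserves volume and inclusions, commutes with dilations, and satisfies $\Su(A+v)=\Su A+P_uv$. It maps convex bodies to convex bodies, because $w_{K,u}$ is concave on $P_uK$, and $0\in K$ implies $0\in\Su K$.

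\begin{lemma}\label{lem:basic}
For $A,A'\in\cM$ and $\lambda,\lambda'\in[0,\frac12]$, we have
\[
\vol(\Su A\sd\Su A')\le\vol(A\sd A'),\qquad \vol(\Su A\sd S_u^{\lambda'}A)=2|\lambda-\lambda'|.
\]
The map $(u,A)\mapsto\Su A$ is continuous.
\end{lemma}

\begin{proof}
The intervals $[-\lambda w,(1-\lambda)w]$, $w\ge0$, are nested. Hence the first volume equals $\int|w_{A,u}-w_{A',u}|$, which is at most $\vol(A\sd A')$. Changing $\lambda$ to $\lambda'$ shifts an interval of length $w$ by $|\lambda-\lambda'|w$, which gives the second formula. Continuity follows from the first formula, the identity $S^\lambda_{Ou}A=O\Su(O^{-1}A)$ for rotations $O$, and the continuity of rotations in $L^1$.
\end{proof}

The next lemma is a standard comparison of metrics; cf.\ \cite{Gro}.

\begin{lemma}\label{lem:metrics}
Let $K,L\in\cK$ with $\varepsilon\coloneqq\vol(K\sd L)\le2^{-n}$, and put $\tau\coloneqq2(n+1)\varepsilon^{1/n}$. Then $\delta(K,L)\le2\tau$ and $d_{\mathrm H}(K,L)\le\tau\diam K$. In particular, $\cK$ is closed in $\cM$.
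\end{lemma}

\begin{proof}
Translate both bodies so that $M\coloneqq K\cap L$ has its centroid at the origin. Then $-M\subset nM$; see \cite{Sch}. Suppose that $x\in K$ lies on the boundary of $(1+\tau')M$ with $\tau'>0$. Choose a linear functional $\xi$ with $\xi\le1$ on $M$ and $\xi(x)=1+\tau'$, and put $s=\tau'/(\tau'+n+1)$. Since $\xi\ge-n$ on $M$, we have $\xi\ge1$ on $(1-s)x+sM\subset K$. Thus $s^n\vol M\le\varepsilon/2$, so $s\le\varepsilon^{1/n}\le\frac12$ and $\tau'\le\tau$. The same argument applies to $L$. Hence $M\subset K,L\subset(1+\tau)M$, and both estimates follow. In particular, a sequence in $\cK$ that converges in $\cM$ is bounded, so its limit is in $\cK$ by the Blaschke selection theorem.
\end{proof}

We now introduce the functional on which the proof rests.

\begin{definition}
Let $K\in\cK$ contain the origin, and let $\psi(x)\coloneqq\inf\{\rho>0\mid x\in\rho K\}\in[0,\infty]$ be its gauge function. For a Borel set $A$ and $a\ge0$, we put
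\begin{equation}\label{eq:q}
q_a(x)\coloneqq\begin{cases}(\psi(x)-a)_+,&x\in A,\\ (a-\psi(x))_+,&x\notin A.\end{cases}
\end{equation}
The \emph{energy} of $A\in\cM$ relative to $K$ is
\[
\cE(A,K)\coloneqq\int q_1=\int_{A\sd K}|\psi-1|=\int_A\psi-\frac n{n+1}.
\]
\end{definition}

The last equality uses $\vol A=\vol K=1$ and $\int_K\psi=n/(n+1)$. For $0<\eta\le1$, the set $\{|\psi-1|\le\eta\}$ has volume at most $2^n\eta$, so $\vol(A\sd K)\le2^n\eta+\cE(A,K)/\eta$. Choosing $\eta=\sqrt{\cE(A,K)}$ if this number is at most one, we get
\begin{equation}\label{eq:energy_controls}
\vol(A\sd K)\le(2^n+1)\sqrt{\cE(A,K)}.
\end{equation}

The following lemma is the Hardy--Littlewood rearrangement inequality with its exact deficit.

\begin{lemma}\label{lem:energy}
Suppose that $\cE(A,K)<\infty$. Then $\cE(\Su A,\Su K)\le\cE(A,K)$ for every $u$. If $K$ contains a half-ball centered at the origin, then there is a Borel function $\alpha$ from the space of lines to $[0,\infty)$ such that
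\[
\cE(A,K)-\int_{\sphere}\cE(\Su A,\Su K)\dint\sigma(u)=\int\!\!\int_\ell q_{\alpha(\ell)}(x)\dint x\dint\Lambda(\ell).
\]
\end{lemma}

\begin{proof}
Let $\psi'$ be the gauge function of $\Su K$. Fix a line $\ell$ parallel to $u$ and write $|E|_\ell$ for the length of $E\cap\ell$. For almost every such line, $|A|_\ell$ and $\int_{A\cap\ell}\psi$ are finite. By the layer-cake formula and the nestedness of the intervals,
\[
\int_{A\cap\ell}\psi=\int_0^\infty|A\setminus\rho K|_\ell\dint\rho,\qquad
\int_{\Su A\cap\ell}\psi'=\int_0^\infty\big(|A|_\ell-|\rho K|_\ell\big)_+\dint\rho .
\]
Let $\alpha(\ell)\coloneqq\inf\{\rho>0\mid|\rho K|_\ell\ge|A|_\ell\}$. The first integrand minus the second is $|\rho K\setminus A|_\ell$ for $\rho<\alpha(\ell)$ and $|A\setminus\rho K|_\ell$ for $\rho>\alpha(\ell)$. It is non-negative, which proves the first claim. If $\alpha(\ell)$ is finite, its integral over $\rho$ equals $\int_\ell q_{\alpha(\ell)}$. If $K$ contains a half-ball centered at the origin, then $|\rho K|_\ell\to\infty$ as $\rho\to\infty$ for $\Lambda$-almost every $\ell$, so $\alpha$ is finite almost everywhere. We set $\alpha=0$ on the exceptional lines and integrate.
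\end{proof}

\section{Boundedness of \texorpdfstring{$\lambda$}{lambda}-Steiner processes}\label{sec:bounded}

For $\lambda<\frac12$, a single step can increase the radius $R(K)\coloneqq\max_{x\in K}|x|$. In this section we show that, on average, the process is pulled back into a fixed ball. We put $\theta\coloneqq\sqrt{1-1/n}$.

\begin{proposition}\label{prop:radius}
There is $C_0=C_0(n)$ such that $\E R(K_t)\le\sqrt n\,\theta^tR(K)+C_0$ for all $\lambda\in[0,\frac12]$, $K\in\cK$ and $t\in\N$.
\end{proposition}

\begin{proof}
Let $w_j$ be the length of a longest chord of $K_{j-1}$ in direction $u_j$, and write $P_j=P_{u_j}$. Then $K_j\subset P_jK_{j-1}+w_j[-u_j,u_j]$. By induction,
\[
R(K_t)\le\|P_t\cdots P_1\|\,R(K)+\sum_{j=1}^tw_j\,|P_t\cdots P_{j+1}u_j| .
\]
For every vector $v$, we have $\int|P_uv|^2\dint\sigma(u)=\theta^2|v|^2$. Passing to the Hilbert--Schmidt norm gives $\E\|P_t\cdots P_1\|\le\sqrt n\,\theta^t$. Conditioning on $u_1,\dots,u_j$ shows that the $j$-th summand has expectation at most $\theta^{t-j}\E w_j$.

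The number $w_j$ is the radial function of $K_{j-1}-K_{j-1}$ at $u_j$. The Rogers--Shephard inequality \cite{RS} states that $\vol(L-L)\le\binom{2n}{n}\vol L$ for every convex body $L$. In polar coordinates, it yields $\E w_j^n\le4^n/\kappa_n$. The claim follows with $C_0=4\kappa_n^{-1/n}/(1-\theta)$.
\end{proof}

Once the radius is bounded, one more step puts the origin into a favorable position with positive probability.

\begin{lemma}\label{lem:good}
For every $R_0>0$ there are $r,p>0$, depending only on $n$ and $R_0$, with the following property. If $K\in\cK$ and $R(K)\le R_0$, then
\begin{equation}\label{eq:good}
\{x\in r\ball\mid\scpr{x,u}\ge0\}\subset\Su K\subset3R_0\ball
\end{equation}
for all $u$ in a set of $\sigma$-measure at least $p$.
\end{lemma}

\begin{proof}
The second inclusion always holds, since $w_{K,u}\le2R_0$. By the Blaschke selection theorem, $K$ contains a ball $v+2r\ball$ with $r=r(n,R_0)>0$. As $|v|\le R_0$, the line $\R u$ passes within distance $r$ of $v$ for a set of directions of measure at least $p(n,R_0)>0$. For these directions, $K$ contains a ball of radius $r$ centered on $\R u$. Hence $w_{K,u}(y)\ge2\sqrt{r^2-|y|^2}$ for $|y|\le r$, and $1-\lambda\ge\frac12$ gives the first inclusion.
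\end{proof}

\section{An isoperimetric inequality for chords}\label{sec:chords}

In this section and the next, $M$ is a convex body with $r\ball\subset M\subset R\ball$, and
\[
\R^n_+\coloneqq\{x\mid x_n>0\},\qquad \Gamma\coloneqq\bd M\cap\R^n_+.
\]
By a \emph{chord} we mean the intersection of $M$ with a line that meets its interior. For a Borel set $E\subset\Gamma$, let $\beta(E)$ be the $\Lambda$-measure of the lines whose chord has one endpoint in $E$ and the other in $\Gamma\setminus E$. Our goal is the following result.

\begin{proposition}\label{prop:cheeger}
There is a constant $C$, depending only on $n$ and $R/r$, such that
\[
\min\{\cH(E),\cH(\Gamma\setminus E)\}\le C\beta(E)\qquad\text{for all Borel sets }E\subset\Gamma.
\]
\end{proposition}

With $\bd M$ in place of $\Gamma$, this would be a conductance bound for the stochastic billiard, of the kind studied by Dieker--Vempala \cite{DV}. The restriction to a half-space matters. If $M\cap\R^n_+$ is a cone, then the chords that join a point near the apex to a distant point of $\Gamma$ are almost tangent. We therefore treat a belt near the equator first, and then move the rest of $\Gamma$ to the belt along a suitable family of lines.

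Both sides scale in the same way, so we assume $r=1$. The constants $c,C>0$ depend only on $n$ and $R$. The outer unit normal $\nu(x)$ exists at $\cH$-almost every $x\in\bd M$, and it satisfies $\scpr{\nu(x),x}\ge1$. Let $\Gamma_0\coloneqq\{x\in\Gamma\mid x_n\le\frac12\}$.

\begin{lemma}\label{lem:belt}
We have $\min\{\cH(\Gamma_0\cap E),\cH(\Gamma_0\setminus E)\}\le C\beta(E)$.
\end{lemma}

\begin{proof}
We apply the area formula to the projection along $u$ and then to the radial projection from the first endpoint of a chord. This gives the classical formula
\begin{equation}\label{eq:kernel}
\beta(E)=\frac2{n\kappa_n}\int_E\int_{\Gamma\setminus E}\frac{\scpr{\nu(x),x-x'}\scpr{\nu(x'),x'-x}}{|x-x'|^{n+1}}\dint\cH(x')\dint\cH(x),
\end{equation}
in which the integrand is non-negative.

Write the points of $\Gamma_0$ as $x=(\varrho\zeta,z)$ with $\zeta\in\mathbb S^{n-2}$, $0<z\le\frac12$ and $\varrho=\varrho(\zeta,z)\in[\frac12,R]$. From $\scpr{\nu,x}\ge1$ we get $\scpr{\nu,(\zeta,0)}\ge1/(2R)$. Hence the measure
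\[
\mathrm d\cH=\varrho^{n-2}\scpr{\nu,(\zeta,0)}^{-1}\dint\zeta\dint z
\]
is comparable to $\mathrm d\zeta\dint z$ on $\Gamma_0$.

Let $x,x'\in\Gamma_0$ satisfy $|\zeta+\zeta'|\le1/(4R)$. The point $v=(\varrho'x+\varrho x')/(\varrho+\varrho')$ lies on $[x,x']$, and $|v|\le\frac14+\frac12$. Therefore
\[
\scpr{\nu(x),x-x'}\ge\scpr{\nu(x),x-v}\ge\tfrac14,
\]
and the same holds with $x$ and $x'$ interchanged. For such pairs, the integrand in \eqref{eq:kernel} is at least $c$.

Fix a partition of $\mathbb S^{n-2}$ into finitely many Borel sets $Q_i$ of positive measure and diameter at most $1/(8R)$. Join $i$ and $j$ if $\overline{Q_i}$ meets $-\overline{Q_j}$. This graph is connected. For $n=2$ this is clear. For $n\ge3$ the sphere is connected, and two cells whose closures share a point $\zeta$ are both joined to the cell containing $-\zeta$.

Let $p_i$ be the proportion of $Q_i\times(0,\frac12]$, with respect to $\mathrm d\zeta\dint z$, that corresponds to points of $E$. If $i$ and $j$ are joined, then \eqref{eq:kernel} gives
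\[
p_i(1-p_j)+p_j(1-p_i)\le C\beta(E).
\]
The left-hand side is at least $\min\{p_i,1-p_i\}$ and at least $|p_i-p_j|$. By connectedness, either all $p_i$ or all $1-p_i$ are at most $C\beta(E)$.
\end{proof}

\begin{lemma}\label{lem:flow}
We have $\cH(E)\le C\beta(E)+C\cH(\Gamma_0\cap E)$.
\end{lemma}

\begin{proof}
Consider the lines $\{(v+z\xi,z)\mid z\in\R\}$, where $(v,\xi)$ ranges over
\[
\Omega\coloneqq U\times\{\xi\in\R^{n-1}\mid|\xi|\le8R\},\qquad U\coloneqq\{v\in\R^{n-1}\mid2R\le|v|\le3R\}.
\]
The density of $\Lambda$ with respect to $\mathrm dv\dint\xi$ is a constant multiple of $(1+|\xi|^2)^{-(n+1)/2}$, so it is at least $c$ on $\Omega$. These lines cross the hyperplane $\{x_n=0\}$ outside $M$. Hence, if such a line has a chord with one endpoint in $\Gamma$, then both its lower endpoint $x^-$ and its upper endpoint $x^+$ are in $\Gamma$. Let $\Omega'\subset\Omega$ be the set of these lines.

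For fixed $\xi$, the projection $x=(y,z)\mapsto v=y-z\xi$ has Jacobian $|\scpr{\nu(x),(\xi,1)}|$ on $\Gamma$. The scalar product is positive at upper endpoints and negative at lower endpoints. Thus
\begin{equation}\label{eq:flux}
C\beta(E)\ge\int_{\Omega'}\big(1_E(x^+)-1_E(x^-)\big)\dint v\dint\xi=\int_EJ\dint\cH,
\end{equation}
where
\[
J(x)\coloneqq\int_{\{\xi\,\mid\,(y-z\xi,\,\xi)\in\Omega\}}\scpr{\nu(x),(\xi,1)}\dint\xi .
\]
Clearly $|J|\le C$. If $z>\frac12$, then $\xi=(y-v)/z$ satisfies $|\xi|\le8R$ for every $v\in U$. Substituting $v$ for $\xi$ and using $U=-U$, we find
\[
J(x)=z^{-n}\int_U\scpr{\nu(x),x-(v,0)}\dint v=z^{-n}\vol_{n-1}(U)\scpr{\nu(x),x}\ge c.
\]
So \eqref{eq:flux} yields $c\,\cH(E\setminus\Gamma_0)\le C\beta(E)+C\cH(\Gamma_0\cap E)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cheeger}]
Since $\beta(E)=\beta(\Gamma\setminus E)$, Lemma~\ref{lem:belt} allows us to assume that $\cH(\Gamma_0\cap E)\le C\beta(E)$. Now Lemma~\ref{lem:flow} applies.
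\end{proof}

\section{A lower bound for the loss of energy}\label{sec:loss}

Let $\psi$ be the gauge function of $M$. It is $(1/r)$-Lipschitz, and $|\nabla\psi|\ge1/R$ almost everywhere. Let $A\subset\R^n_+$ be a Borel set with
\[
\vol A=\vol(M\cap\R^n_+)\eqqcolon V\qquad\text{and}\qquad\int_A\psi<\infty .
\]
In this section, $q_a$ is defined by \eqref{eq:q} on $\R^n_+$ and is zero elsewhere. The constants $c,C>0$ depend only on $n$, $r$ and $R$.

\begin{proposition}\label{prop:loss}
For every Borel function $\alpha$ from the space of lines to $[0,\infty)$, we have
\[
\int q_1\le C\int\!\!\int_\ell q_{\alpha(\ell)}(x)\dint x\dint\Lambda(\ell).
\]
\end{proposition}

In words, if $A$ is close to some sublevel set of $\psi$ on each line, then one level serves for all lines. We will apply Proposition~\ref{prop:cheeger} on each level surface $\rho\Gamma$ and integrate over $\rho$, in the spirit of Cheeger's inequality. The three lemmas below control the parts of $A$ that this argument does not see.

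We fix $\alpha$ and define a measure on $\R^n_+$ by
\[
D(E)\coloneqq\int\!\!\int_{\ell\cap E}q_{\alpha(\ell)}(x)\dint x\dint\Lambda(\ell).
\]
Its total mass is denoted by $D$. Because $\psi$ is $(1/r)$-Lipschitz, every line $\ell$ and every Borel function $h\ge0$ satisfy
\begin{equation}\label{eq:area}
\int_0^\infty\sum_{x\in\ell,\ \psi(x)=\rho}h(x)\dint\rho\le\frac1r\int_\ell h .
\end{equation}

The first lemma compares pairs of points. It plays the role of the two-point estimate for polarizations in \cite{BF}.

\begin{lemma}\label{lem:pairs}
Let $X\subset A$ and $Y\subset\R^n_+\setminus A$ be Borel sets with $\diam(X\cup Y)\le\Delta$. If $\psi(x)-\psi(y)\ge\tau$ for all $x\in X$ and $y\in Y$, then
\[
\tau\vol X\vol Y\le\kappa_n\Delta^nD(X\cup Y).
\]
\end{lemma}

\begin{proof}
Let $\ell$ be the line through $x\in X$ and $y\in Y$. Then $\tau\le q_{\alpha(\ell)}(x)+q_{\alpha(\ell)}(y)$. We integrate over $X\times Y$. By polar coordinates around $x$ and \eqref{eq:fubini}, the first term contributes at most $\kappa_n\Delta^nD(X)$. In the same way, the second contributes at most $\kappa_n\Delta^nD(Y)$.
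\end{proof}

Next we choose the common level. Let $\cL$ be the set of non-horizontal lines that meet the disk $\{x\mid x_n=0,\ |x|\le r/4\}$. The number $\omega\coloneqq\Lambda(\cL)\in(0,\infty)$ depends only on $n$ and $r$. Since $\psi\le\frac14$ on this disk, each $\ell\in\cL$ meets $\rho\Gamma$ in exactly one point $x(\ell,\rho)$ for every $\rho>\frac14$. Let $a$ be a median of $\alpha$ on $\cL$ with respect to $\Lambda$, and put
\[
W\coloneqq(A\sd aM)\cap\R^n_+,\qquad\text{so that}\qquad q_a=|\psi-a|\,1_W .
\]
The set $aM\cap\R^n_+$ minimizes $\int_E(\psi-a)$ among all $E\subset\R^n_+$. Therefore
\begin{equation}\label{eq:q1qa}
\int q_1=\int_A(\psi-a)-\int_{M\cap\R^n_+}(\psi-a)\le\int q_a<\infty .
\end{equation}

\begin{lemma}\label{lem:small}
We have $\int q_1\le C(1+D)$. For every $\varepsilon>0$ there is $c_0=c_0(\varepsilon,n,r,R)>0$ such that $D\le c_0$ implies $|a-1|\le\varepsilon$ and $\vol W\le\varepsilon$.
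\end{lemma}

\begin{proof}
Let $T_k\coloneqq\{x\in\R^n_+\mid2^k\le\psi(x)<2^{k+1}\}$. For $k\ge3$ we have $\vol T_{k-2}\ge2V$, so $\vol(T_{k-2}\setminus A)\ge c2^{nk}$. Lemma~\ref{lem:pairs} with $X=A\cap T_k$, $Y=T_{k-2}\setminus A$ and $\tau=2^{k-1}$ gives $2^k\vol(A\cap T_k)\le CD(T_k\cup T_{k-2})$. Summing over $k$, we get
\begin{equation}\label{eq:far}
\int_{A\cap\{\psi\ge8\}}\psi\le CD .
\end{equation}
Let $Y\coloneqq(M\cap\R^n_+)\setminus A$ and $s\coloneqq\vol Y=\vol(A\setminus M)$. By \eqref{eq:far}, we have $\int q_1\le8s+CD$. Since $s\le V\le C$, the first claim follows.

Now let $D\le1$. Put $\tau=cs$, where $c$ is so small that $\{1<\psi<1+\tau\}$ has volume at most $s/2$. By \eqref{eq:far}, the set $X\coloneqq A\cap\{1+\tau\le\psi<8\}$ has volume at least $s/2-CD$. Lemma~\ref{lem:pairs} gives $cs^2(s/2-CD)\le CD$. Hence $s\le CD^{1/3}$ and $\int q_1\le CD^{1/3}$.

Let $\gamma\coloneqq\min\{|a-1|,\frac12\}$, and suppose first that $a>1$. The lines $\ell\in\cL$ with $\alpha(\ell)\ge a$ have measure at least $\omega/2$. For these lines and $\rho\in[1+\frac\gamma3,1+\frac{2\gamma}3]$, we have $q_1+q_{\alpha(\ell)}\ge\gamma/3$ at the point $x(\ell,\rho)$, whether or not it belongs to $A$. By \eqref{eq:area} and \eqref{eq:fubini},
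\[
\frac\omega2\cdot\frac{r\gamma^2}9\le\int q_1+D\le CD^{1/3}.
\]
If $a<1$, the same estimate follows from the lines with $\alpha(\ell)\le a$ and the levels $\rho\in[1-\frac{2\gamma}3,1-\frac\gamma3]$. Thus $|a-1|$ is small when $D$ is small, and so is $\vol W\le2s+V|a^n-1|$.
\end{proof}

From now on we assume $a>0$. We cut $\R^n_+\setminus a\Gamma$ into cells whose size is at most a constant times their distance from $a\Gamma$. For each $\eta\in\{2^k\mid k\in\mathbb Z\}$ and each sign $\pm$, intersect the shell
\[
\{x\in\R^n_+\mid\eta\le\pm(\psi(x)-a)<2\eta\}
\]
with the half-open cubes of a grid of mesh $\eta$. Enumerate all non-empty pieces as $X_j$, and let $\eta_j$ be the mesh of $X_j$. Choose $x_j\in X_j$, let $x_j'$ be the positive multiple of $x_j$ with $\pm(\psi(x_j')-a)=\eta_j/2$, and put
\[
Y_j\coloneqq\big(x_j'+\tfrac14r\eta_j\ball\big)\cap\R^n_+ .
\]
Then $\vol Y_j\ge c\eta_j^n$ and $\diam(X_j\cup Y_j)\le C\eta_j$, and
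\begin{equation}\label{eq:companion}
\tfrac14\eta_j\le\pm(\psi-a)\le\tfrac34\eta_j\qquad\text{on }Y_j .
\end{equation}
By \eqref{eq:companion}, a point can lie in sets $Y_j$ for at most two values of the mesh. Hence it lies in at most $C$ of the sets $X_j\cup Y_j$. We call $j$ \emph{heavy} if $\vol(Y_j\cap W)>\frac12\vol Y_j$, and \emph{light} otherwise.

\begin{lemma}\label{lem:cells}
We have
\[
\sum_{j\ \mathrm{light}}\int_{X_j}q_a\le CD\qquad\text{and}\qquad\sum_{j\ \mathrm{heavy}}\eta_j^{n+1}\le C\int q_a .
\]
\end{lemma}

\begin{proof}
Let $j$ be light. One of the sets $X_j\cap W$ and $Y_j\setminus W$ is contained in $A$, and the other is disjoint from $A$. For both signs, \eqref{eq:companion} shows that $\psi$ is larger by at least $\eta_j/4$ on the set that is contained in $A$. As $\vol(Y_j\setminus W)\ge c\eta_j^n$, Lemma~\ref{lem:pairs} gives
\[
\int_{X_j}q_a\le2\eta_j\vol(X_j\cap W)\le CD(X_j\cup Y_j).
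\]
If $j$ is heavy, then $\int_{Y_j}q_a\ge c\eta_j^{n+1}$ by \eqref{eq:companion}. Both claims follow by summation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loss}]
By the first part of Lemma~\ref{lem:small}, we may assume that $D$ is smaller than a constant of our choice. A heavy index satisfies $c\eta_j^n\le\vol W$. By the second part of that lemma, we may therefore assume that $|a-1|\le\frac14$ and that $\eta_j\le\frac18$ for all heavy $j$. Then all heavy cells lie in $\{\psi\in I\}$, where $I\coloneqq[\frac12,2]$. Lemma~\ref{lem:cells} and the coarea formula give
\begin{equation}\label{eq:levels}
\int q_a\le CD+R\int_I|\rho-a|\,\cH(W\cap\rho\Gamma)\dint\rho .
\end{equation}

We first consider the set $I_0$ of levels $\rho\in I$ with $\cH(\rho\Gamma\setminus W)<\omega/4$. Let $\rho\in I_0$. The lines $\ell\in\cL$ with $x(\ell,\rho)\notin W$ have measure less than $\omega/4$. Since $a$ is a median, the lines $\ell\in\cL$ with
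\[
x(\ell,\rho)\in W\qquad\text{and}\qquad(\alpha(\ell)-a)(\rho-a)\le0
\]
have measure at least $\omega/4$. Each of them satisfies $q_{\alpha(\ell)}(x(\ell,\rho))\ge|\rho-a|$. By \eqref{eq:area}, we get $\int_{I_0}|\rho-a|\dint\rho\le CD$. As $\cH(\rho\Gamma)\le C$ on $I$, the levels in $I_0$ contribute at most $CD$ to \eqref{eq:levels}.

For $\rho\in I\setminus I_0$, we have $\cH(W\cap\rho\Gamma)\le C\cH(\rho\Gamma\setminus W)$. So Proposition~\ref{prop:cheeger}, applied to $\rho M$, bounds $\cH(W\cap\rho\Gamma)$ by $C$ times the measure of the lines whose chord in $\rho M$ has one endpoint in $W\cap\rho\Gamma$ and the other in $\rho\Gamma\setminus W$. Let $\mathcal P$ be the set of all such pairs $(\ell,\rho)$ with $\rho\in I\setminus\{a\}$. We obtain
\begin{equation}\label{eq:pairs}
\int q_a\le CD+C\int_{\mathcal P}|\rho-a|\dint\rho\dint\Lambda(\ell).
\end{equation}

For $(\ell,\rho)\in\mathcal P$, exactly one endpoint of the chord is in $A$. Hence $q_{\alpha(\ell)}=|\rho-\alpha(\ell)|$ at one of the two endpoints. The endpoint that lies in $W$ is denoted by $x$, and it satisfies $q_a(x)=|\rho-a|$. We fix $\varepsilon\in(0,1)$ and cover $\mathcal P$ by three sets.
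\begin{enumerate}[label=(\alph*)]
\item The pairs with $|\rho-\alpha(\ell)|\ge\varepsilon|\rho-a|$. By \eqref{eq:area}, they contribute at most $D/(r\varepsilon)$ to the integral in \eqref{eq:pairs}.
\item The pairs for which $x$ is in a light cell. By \eqref{eq:area}, \eqref{eq:fubini} and Lemma~\ref{lem:cells}, they contribute at most $CD$.
\item The remaining pairs. Here $x\in X_j$ for a heavy $j$, and we have $|\rho-a|<2\eta_j$ and $|\rho-\alpha(\ell)|<2\varepsilon\eta_j$. The lines that meet $X_j$ have measure at most $C\eta_j^{n-1}$. So the index $j$ contributes at most $C\varepsilon\eta_j^{n+1}$, and the total is at most $C\varepsilon\int q_a$ by Lemma~\ref{lem:cells}.
\end{enumerate}
Altogether, $\int q_a\le CD/\varepsilon+C\varepsilon\int q_a$, where $C$ does not depend on $\varepsilon$. We choose $\varepsilon$ with $C\varepsilon\le\frac12$ and conclude by \eqref{eq:q1qa}.
\end{proof}

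\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The previous results combine into a contraction over two steps.

\begin{lemma}\label{lem:contraction}
For every $R_0>0$ there is $\gamma=\gamma(n,R_0)\in(0,1)$ with the following property. If $0\in K\in\cK$, $R(K)\le R_0$, $A\in\cM$ and $\cE(A,K)<\infty$, then
\[
\E\,\cE(A_2,K_2)\le(1-\gamma)\,\cE(A,K).
\]
\end{lemma}

\begin{proof}
Condition on a direction $u_1$ for which \eqref{eq:good} holds, and choose coordinates in which $u_1$ is the last basis vector. The body
\[
M\coloneqq\{(y,z)\mid y\in P_{u_1}K,\ |z|\le(1-\lambda)w_{K,u_1}(y)\}
\]
is convex, coincides with $K_1$ on $\R^n_+$, and satisfies $r\ball\subset M\subset3R_0\ball$. In particular, $M$ and $K_1$ have the same gauge function on $\R^n_+$. Both $M\cap\R^n_+$ and $A_1\cap\R^n_+$ have volume $1-\lambda$.

If $\lambda>0$, then the map $(y,z)\mapsto(y,-\frac{\lambda}{1-\lambda}z)$ sends the upper parts of $A_1$ and of all dilates of $K_1$ onto their lower parts, and its Jacobian is at most one. If $\lambda=0$, the lower parts are null sets. In both cases, $\R^n_+$ carries at least half of the energy $\cE(A_1,K_1)$.

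We apply Proposition~\ref{prop:loss} to $M$, $A_1\cap\R^n_+$ and the function $\alpha$ that Lemma~\ref{lem:energy} provides for $(A_1,K_1)$. It follows that
\[
\cE(A_1,K_1)-\E[\cE(A_2,K_2)\mid u_1]\ge\frac1{2C}\,\cE(A_1,K_1).
\]
The energy never increases, and \eqref{eq:good} has probability at least $p$. So the claim holds with $\gamma=p/(2C)$, where we may assume $C\ge1$.
\end{proof}

To combine this contraction with the bound on the radius, we use a square-root weighting taken from Hairer--Mattingly--Scheutzow \cite{HMS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $m(A)<\infty$. Write $\cE_t\coloneqq\cE(A_t,B_t)$ and $R_t\coloneqq R(B_t)$, and let $\cF_t$ be generated by $u_1,\dots,u_t$. Then $\cE_0\le m(A)/R(B)$, and $(\cE_t)$ is non-increasing. Choose $b\ge2$ with $\sqrt n\,\theta^b\le\frac14$. By Proposition~\ref{prop:radius},
\[
\E[R_{t+b}\mid\cF_t]\le\tfrac14R_t+C_0 .
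\]
Let $\gamma$ be given by Lemma~\ref{lem:contraction} for the radius bound $4C_0$, and put
\[
s\coloneqq\frac{\gamma}{2C_0},\qquad V_t\coloneqq\sqrt{\cE_t(1+sR_t)} .
\]
By the Cauchy--Schwarz inequality,
\[
\E[V_{t+b}\mid\cF_t]^2\le\E[\cE_{t+b}\mid\cF_t]\,\big(1+\tfrac14sR_t+sC_0\big).
\]
If $R_t\le4C_0$, the right-hand side is at most $(1-\gamma)(1+\frac\gamma2)V_t^2\le(1-\frac\gamma2)V_t^2$. If $R_t>4C_0$, it is at most
\[
\cE_t\big(1+\tfrac12sR_t\big)\le\frac{1+\gamma}{1+2\gamma}\,V_t^2 .
\]
Hence $\E V_{kb}\le\vartheta^kV_0$ for some $\vartheta=\vartheta(n)<1$. Since $(\cE_t)$ is non-increasing, we get
\[
\E\sqrt{\cE_t}\le\vartheta^{\lfloor t/b\rfloor}V_0\le Ce^{-ct}\sqrt{m(A)} .
\]
The theorem now follows from \eqref{eq:energy_controls}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
By Theorem~\ref{thm:main}, Markov's inequality and the Borel--Cantelli lemma, almost surely $\vol(K_t\sd L_t)\le e^{-ct/2}$ for all large $t$. In the same way, Proposition~\ref{prop:radius} gives $R(K_t)\le t^2$ for all large $t$. Lemma~\ref{lem:metrics} yields both estimates, with a smaller $c$. For (i), take $L=B$, which is fixed by Steiner symmetrization. For (ii), take a triangle $L$. The chord-length function of a triangle is a tent function, so every $L_t$ is a triangle.
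\end{proof}

\begin{remark}\label{rem:sharp}
The decay cannot be faster than exponential. Let $A=B+v$ with $v\ne0$. Then $A_t=B_t+v_t$, where $v_t=P_{u_t}\cdots P_{u_1}v$. Considering the chords parallel to $v_t$, we see that
\[
\vol(A_t\sd B_t)\ge\min\{1,|v_t|/\diam B_t\}.
\]
The ratios $|v_t|/|v_{t-1}|$ are independent and identically distributed, and their logarithms are integrable. Almost surely, $\diam B_t\le t^2$ for all large $t$. By the law of large numbers, $\vol(A_t\sd B_t)\ge e^{-Ct}$ for all large $t$, with $C=C(n)$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} extends to functions. Let $f\ge0$ be bounded, Borel and supported in $R\ball$, and let $f_t$ be obtained by applying the process to the superlevel sets of $f$. Let $g_t$ be the rearrangement of $f$ whose superlevel sets are dilates of $B_t$. By scaling, a superlevel set $A$ of volume $v$ satisfies
\[
\E\vol(A_t\sd v^{1/n}B_t)\le Ce^{-ct}R^{1/2}v^{1-1/(2n)}.
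\]
Integrating over the levels gives $\E\|f_t-g_t\|_1\le Ce^{-ct}R^n\|f\|_\infty$.
\end{remark}

\section{The random limit body}\label{sec:limit}

In this section we use the method of backward iteration; see Diaconis--Freedman \cite{DF}. We write $Z_t(A)\coloneqq S^\lambda_{u_1}\cdots S^\lambda_{u_t}A$. For fixed $t$, the pair $(Z_t(A),Z_t(B))$ has the same law as $(A_t,B_t)$.

\begin{lemma}\label{lem:simultaneous}
Almost surely, $\vol(A_t\sd B_t)\to0$ and $\vol(Z_t(A)\sd Z_t(B))\to0$ for all $A\in\cM$ simultaneously.
\end{lemma}

\begin{proof}
For a fixed bounded set $A$, both expectations are summable in $t$ by Theorem~\ref{thm:main}. Thus the claim holds almost surely for a countable family of bounded sets that is dense in $\cM$. It extends to all of $\cM$ because the operations are non-expansive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We have $Z_{t+1}(B)=Z_t(S^\lambda_{u_{t+1}}B)$ and $S^\lambda_{u_{t+1}}B\subset3B$. Conditioning on $u_{t+1}$ and applying Theorem~\ref{thm:main}, we get
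\[
\E\vol(Z_{t+1}(B)\sd Z_t(B))\le Ce^{-ct}.
\]
Hence $Z_t(B)$ converges almost surely to a limit $Z^\lambda$, which is in $\cK$ by Lemma~\ref{lem:metrics}, and $\E\vol(Z_t(B)\sd Z^\lambda)\le Ce^{-ct}$. Part (i) follows from Lemma~\ref{lem:simultaneous}, Theorem~\ref{thm:main} and the inequality $m(A)\ge m(B)$.

By continuity, almost surely
\begin{equation}\label{eq:cocycle}
Z^\lambda(u_1,u_2,\dots)=S^\lambda_{u_1}Z^\lambda(u_2,u_3,\dots),
\end{equation}
so $\mu_\lambda$ is stationary. Let $F$ be bounded and continuous on $\cM$. For every $A\in\cM$, we have $\E F(A_t)=\E F(Z_t(A))\to\int F\dint\mu_\lambda$. Integrating over $A$ with respect to any stationary distribution shows that this distribution equals $\mu_\lambda$. This proves (ii).

The first two claims in (iii) follow from (i), applied to the ball and to a triangle, because a convex body that is a limit of triangles is a triangle. By Lemma~\ref{lem:basic}, the sets $Z_t(B)$ for the parameters $\lambda$ and $\lambda'$ are at distance at most $2t\varepsilon$. Thus
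\[
\E\vol(Z^\lambda\sd Z^{\lambda'})\le2t\varepsilon+Ce^{-ct},
\]
and we choose $t=\lceil c^{-1}\log(1/\varepsilon)\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
Extend the directions to an independent family $(u_t)_{t\in\mathbb Z}$ with law $\sigma$, and put $Y_t\coloneqq Z^\lambda(u_t,u_{t-1},\dots)$. This sequence is stationary and ergodic, and almost surely all its terms are in $\cA_\lambda$. By \eqref{eq:cocycle}, we have $Y_t=S^\lambda_{u_t}Y_{t-1}$. So Lemma~\ref{lem:simultaneous} shows that, almost surely, $\vol(A_t\sd Y_t)\to0$ for all $A\in\cM$.

Since $\cM$ is separable, Birkhoff's theorem implies that the empirical distributions of $(Y_t)$ converge weakly to $\mu_\lambda$ almost surely. The same then holds for $(A_t)$. Every neighborhood of a point of $\cA_\lambda$ is therefore visited infinitely often. There are no other accumulation points, because $\cA_\lambda$ is closed and contains $Y_t$. This proves (i).

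The ``only if'' part of (ii) follows from (i). For the converse, note that $\mu_\lambda$ is the image of $\sigma\otimes\mu_\lambda$ under the continuous map $(u,A)\mapsto\Su A$. Hence $\Su\cA_\lambda\subset\cA_\lambda$ for every $u$. Starting from a member of the closed set $\cA_\lambda$, one can thus only approach members of $\cA_\lambda$.

Now let $K\in\cK$ and fix $L\in\cA_\lambda$. By (i) and Lemma~\ref{lem:metrics}, the process $(K_t)$ almost surely visits $\{K'\in\cK\mid\diam K'\le\diam L+1\}$ infinitely often. This set is $\delta$-compact by the Blaschke selection theorem, which proves (iii).

If all members of $\cA_\lambda$ are $G$-equivalent, then every $L_t$ is $G$-equivalent to $L$, and Corollary~\ref{cor:convex} gives exponential convergence of $(K_t)$ modulo $G$. Otherwise, (i) and Lemma~\ref{lem:metrics} show that $(K_t)$ almost surely has two accumulation points that are not $G$-equivalent. This proves (iv).
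\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Our results answer Question~\ref{q:main} in each fixed dimension, but the proof gives no useful dependence on $n$. Constants that are at least exponential in $n$ already enter in Lemma~\ref{lem:good} and Proposition~\ref{prop:cheeger}. In view of Klartag's polynomial bounds for Steiner symmetrization \cite{Kla}, we ask the following.

\begin{question}
Does Theorem~\ref{thm:main} hold with $1/c$ and $\log C$ bounded by a polynomial in $n$, uniformly in $\lambda$?
\end{question}

By Theorem~\ref{thm:attractor}(ii), for every $n$ and $\lambda$ there are convex bodies that can be approximated from every initial set. This answers \cite[Question~7.3]{KS} only in a weak form. A universal body in the sense of \cite[Def.~1.4]{KS} must be the limit of an entire process, while we obtain it along a subsequence. Likewise, Theorem~\ref{thm:attractor}(iv) reduces \cite[Conj.~7.4]{KS} to the statement that, for $n\ge3$ and $\lambda<\frac12$, the attractor contains two affinely inequivalent bodies. We do not address that statement here.

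Finally, Theorem~\ref{thm:limit} does not yield a reverse isoperimetric inequality, such as a solution of Sylvester's problem for $n\ge3$. It does identify the object that takes the place of the ball and the triangle in general, and little is known about this object.

\begin{question}
What is the boundary regularity of $Z^\lambda$ for $0<\lambda<\frac12$? What is the facial structure of $Z^0$ for $n\ge3$?
\end{question}

\end{document}
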